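# Krylov–Safonov estimates fail for nonlocal kinetic equations and for singular jump kernels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that nonlocal kinetic equations in non-divergence form, with even kernels comparable to that of the fractional Laplacian of order $\alpha$, have no interior modulus of continuity depending only on the ellipticity constants. This holds for $\alpha<3/2$ in dimensions $d\ge2$, and for $\alpha<4/3$ when $d=1$. For sufficiently long Kolmogorov chains it holds for any given $\alpha<2$. For $\alpha<4/3$, the scale-invariant Hölder estimate fails for every degenerate Ornstein–Uhlenbeck structure satisfying the Kalman condition. The same construction disproves the Hölder estimate for elliptic operators with jumps along the coordinate axes, for all $\alpha\in(0,2)$ and $d\ge2$. This answers a question of Fernández-Real and Ros-Oton.

## 1. Introduction

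Let $\alpha\in(0,2)$, and let $A,B$ be matrices satisfying the Kalman rank condition, with $B$ injective on $\mathbb R^d$. Consider

$$\partial_tu=Az\cdot\nabla u+\mathcal L_Ku,\qquad \mathcal L_Ku=\frac12\int_{\mathbb R^d}\big(u(t,z+Bw)+u(t,z-Bw)-2u(t,z)\big)\frac{K(t,z,w)}{|w|^{d+\alpha}}\,dw, \tag{1}$$

where

$$\lambda\le K\le\Lambda,\qquad K(t,z,w)=K(t,z,-w). \tag{2}$$

The model case is the Kolmogorov chain

$$z=(z_1,\dots,z_n)\in(\mathbb R^d)^n,\qquad Az=(0,z_1,\dots,z_{n-1}),\qquad Bw=(w,0,\dots,0). \tag{3}$$

For $n=2$, with $v=z_1$ and $x=-z_2$, this is the kinetic equation $\partial_tu+v\cdot\nabla_xu=\mathcal L_Ku$.

Marino [14] proved Schauder estimates for general Kalman pairs and state-independent Lévy measures, including singular ones. For Hölder continuous coefficients in the kinetic case, see [8, 10]. A non-perturbative theory, and in particular a theory of fully nonlinear equations, needs a Hölder estimate that uses only (2).

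### Previous results

- In the non-degenerate case such an estimate holds. See Bass–Levin [2], Caffarelli–Silvestre [4] and, for parabolic equations with more irregular kernels, Schwab–Silvestre [15].
- For nonlocal kinetic equations it holds under additional cancellation conditions of divergence type, by Imbert–Silvestre [11].
- For second-order kinetic equations in non-divergence form it was conjectured by Silvestre [16, Conjecture 8.1] and proved in 2026. See Hao–Zhang [9], and the exposition by Loher, Mooney, Mouhot, Niebel, Silvestre and Zhu [13] of a proof found by the AI system Astra.
- For elliptic equations with general, possibly singular, Lévy measures, the estimate is Open Question 3.4 in the book of Fernández-Real and Ros-Oton [5]. Positive results require a lower bound on the kernel on sets of positive density [15], or continuity or small oscillation in $x$ [1, 6].
- Jiang and Xu [12] showed that integral Aleksandrov–Bakelman–Pucci estimates fail under (2) in the elliptic case. Their operators do satisfy the Hölder estimate.

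To my knowledge, both the Hölder estimate for degenerate equations (1)–(2) and the question in [5] have remained open.

### New results

**Theorem 1.** Consider the chain (3) with $n\ge2$ and $d\ge1$, and let

$$0<\alpha<\min\Big\{2-\frac1n,\ \frac{2nd}{nd+1}\Big\}.$$

There are constants $0<\lambda<\Lambda$, depending only on $\alpha,n,d$, with the following property. For every $\varepsilon>0$ there are a smooth $K$ satisfying (2), a classical solution $u$ of (1) on $[-1,0]\times\mathbb R^{nd}$, and a point $\zeta$, such that

$$0\le u\le1,\qquad |\zeta|\le\varepsilon,\qquad u(0,0)-u(0,\zeta)\ge1-\varepsilon .$$

Here "classical" means $C^1$ in $t$ and smooth in $z$, with bounded $z$-derivatives. For the kinetic equation, the range is $\alpha<3/2$ if $d\ge2$ and $\alpha<4/3$ if $d=1$.

For a general Kalman pair, let $n$ be the least integer such that $[B,AB,\dots,A^{n-1}B]$ has full rank. As in [14], let $E_j$ be the orthogonal projection onto the part of $\sum_{i<j}\operatorname{Im}A^iB$ orthogonal to $\sum_{i<j-1}\operatorname{Im}A^iB$. Define the intrinsic cylinders

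$$Q_r=\Big\{(t,z):-r^\alpha<t\le0,\ \sum_{j=1}^n|E_jz|^{1/(1+\alpha(j-1))}<r\Big\}.$$

**Corollary 2.** Let $(A,B)$ be any Kalman pair with $n\ge2$, and let $\alpha<2n/(n+1)$. For suitable $0<\lambda<\Lambda$, there are no constants $C,\theta>0$ such that

$$\operatorname{osc}_{Q_{\varrho r}}u\le C\varrho^{\theta}\Big(\|u\|_\infty+r^\alpha\|\partial_tu-Az\cdot\nabla u-\mathcal L_Ku\|_{L^\infty(Q_r)}\Big)$$

holds for all $\varrho,r\in(0,1]$, all smooth $K$ satisfying (2), and all bounded classical $u$ on $[-r^\alpha,0]$.

**Theorem 3.** For every $\alpha\in(0,2)$ and $d\ge2$ there are $0<\lambda<\Lambda$ with the following property. For every $\varepsilon>0$ there are smooth coefficients $\lambda\le K_j(x,h)\le\Lambda$, even in $h$, a function $u\in C_b^\infty(\mathbb R^d)$ with $|u|\le2$, and a point $|\zeta|\le\varepsilon$, such that

$$\sum_{j=1}^d\int_{\mathbb R}\big(u(x+he_j)+u(x-he_j)-2u(x)\big)\frac{K_j(x,h)}{|h|^{1+\alpha}}\,dh=0\quad\text{for }|x|<1,$$

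and $u(0)-u(\zeta)\ge1-\varepsilon$.

These Lévy measures are comparable, from above and below, to that of the cylindrical stable process. They therefore satisfy the ellipticity conditions of [5] and condition [ND] of [14], uniformly in $x$.

The ratio $\Lambda/\lambda$ is large in all three results. We do not decide the kinetic case for $\alpha\ge3/2$, or for $\alpha\ge4/3$ when $d=1$.

### Idea of the proof

We add symmetric jumps at $N$ scales to a stable process, so that the state stays near a sparse lattice at each scale. The added kernel is bounded by $\Lambda|w|^{-d-\alpha}$, uniformly in $N$, and its total rate is of order $q^N$. Suppose that two nearby copies of this process have laws whose overlap is $o(q^{-N})$. Then one kernel can drive both copies with negligible error, and the backward equation has a solution that separates their starting points.

The difficulty is that a macroscopic jump occurs in the last $q^{-N}$ units of time with probability of order $q^{-N}$, and it erases all information in the velocity. This is the mechanism behind the non-degenerate Hölder estimate. In a chain, however, the position still remembers the lattices. Reading it requires a guess of the earlier velocity, and the upper bound on $\alpha$ ensures that the information gained exceeds the cost of this guess.

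We use three classical devices: the doubling strategy in a fair game, dead-beat control, and Markovian projection [7]. Concentration of adjoint solutions over many scales is also the mechanism in [12]. Here we need a rate of concentration that beats the jump rate.

## 2. The controlled process

In Sections 2–4 we consider the chain (3) with arbitrary $n,d\ge1$ and $\alpha\in(0,2)$.

### Parameters

Fix $0<\gamma<\min\{1,2-\alpha\}$ and $0<\eta<1/2$. Choose integers $\ell,m,L$ with

$$\ell\ge3/\eta,\qquad \alpha m\ge(1+\alpha)\ell+1,\qquad L\ge(m+2)/\eta. \tag{4}$$

Put $\delta=\frac13\min\{2-\alpha-\gamma,\,2-2\gamma\}$ and $p=\max\{2,\alpha(L+1)/\delta\}$.

Let $q$ be an integer, sufficiently large in terms of these parameters. The number of levels $N\ge2m$ is arbitrary, and $N'=N-m$. **Constants $C$ may depend on the earlier parameters, but not on $q$, $N$ or time.** For $k\in\mathbb Z$ set

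$$b=q^{1/\alpha},\qquad \tau_k=q^{-k},\qquad r_k=b^{-k},\qquad M=\lceil(\log q)^2\rceil,\qquad \lambda=2^{-M}.$$

Let $\rho_k$ be the power of $2$ in $(\frac12b^\gamma r_k,\,b^\gamma r_k]$. Then $\rho_k\mathbb Z\subset\rho_{k+1}\mathbb Z$ and $\rho_{k+1}\le r_k\le\rho_k$. As $q\to\infty$, $M$ grows more slowly than any power of $q$, and $2^{-M}$ decays faster than any power.

### Lattices

Define $|z|_k=\max_j\tau_k^{1-j}|z_j|_\infty$. By the Vandermonde determinant and scaling, every $z$ has a unique representation

$$z=\sum_{j=0}^{n-1}e^{-j\tau_kA}Bc_j,\qquad c_j\in\mathbb R^d,\qquad C^{-1}|z|_k\le\max_j|c_j|\le C|z|_k.$$

Put $\phi_k(z)=c_0$ and $\Pi_k=\mathrm{Id}-B\phi_k$. Let $\Gamma_k$ be the lattice of points for which all $c_j\in\rho_k\mathbb Z^d$.

We have $\Pi_k\Gamma_k\subset\Gamma_k$. Since $(e^{-\tau_kA}-\mathrm{Id})^n=0$, we also have $e^{\tau_kA}\Gamma_k=\Gamma_k$. The map $e^{\tau_kA}\Pi_k$ is the shift $(c_0,\dots,c_{n-1})\mapsto(c_1,\dots,c_{n-1},0)$, so

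$$\Pi_k(e^{\tau_kA}\Pi_k)^{n-1}=0. \tag{5}$$

Let $\mathsf d_k(t,z)$ be the $|\cdot|_k$-distance from $z$ to $e^{tA}\Gamma_k$. It is at most $C\rho_k$. The maps $\Pi_k$ and $e^{uA}$, for $|u|\le(n+1)\tau_k$, have operator norm at most $C$ for $|\cdot|_k$.

### Construction

Fix a starting time $\vartheta\in[0,1)$. All processes vanish on $(-\infty,\vartheta]$, and all estimates will be uniform in $\vartheta$. Let $S$ be the symmetric stable process with Lévy measure $\lambda|w|^{-d-\alpha}dw$, started at time $\vartheta$. We construct

$$V=S+\sum_{k=1}^NV^k,\qquad dZ_t=AZ_t\,dt+B\,dV_t.$$

A *period* of level $k$ is an interval $(s,s+\tau_k]$ with $s\in\tau_k\mathbb Z$. Its *window* is $(s,s+\tau_{k+m}]$. If $s\ge\vartheta$, an independent Poisson clock of rate $4M/\tau_{k+m}$ runs in this window.

Let $y_0\in\rho_{k+1}\mathbb Z^d$ be a nearest point to $\phi_k(Z_s)$, with a fixed rule for ties. At the $j$-th ring, for $j\le M$, let $h_j$ be the vector from $y_{j-1}$ to a nearest point of $\rho_k\mathbb Z^d$. Draw an independent fair sign $\epsilon_j$ and an independent $\xi_j$, uniform in the ball of radius $r_{k+m}$. Then

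$$y_j=y_{j-1}+\epsilon_jh_j,\qquad V^k\text{ jumps by }\epsilon_jh_j+\xi_j.$$

Otherwise $V^k$ is constant. There are finitely many rings in bounded time, so this defines $Z$. Note that $h_j\in\rho_{k+1}\mathbb Z^d$ and $|h_j|\le C\rho_k$.

The window *succeeds* if there are at least $M$ rings and one of the first $M$ signs is $+1$. In that case $y_M\in\rho_k\mathbb Z^d$. Given the past, the failure probability is at most $2^Me^{-2M}+2^{-M}\le2^{1-M}$. Windows with $s<\vartheta$ have $Z_s=0$, contain no jumps of their level, and are declared successful.

Let $(\mathcal F_t)$ be the natural filtration of $S$ and the marked clocks. Each $V^k$ is a martingale. Its predictable jump intensity has a density in $w$ that is even and at most $CMr_{k+m}^{-d-\alpha}\mathbf 1_{|w|\le C\rho_k}$. Summing geometric series, the intensity $\pi_t(w)$ of $V-S$ satisfies

$$\pi_t(w)=\pi_t(-w),\qquad 0\le\pi_t(w)\le\Lambda_0|w|^{-d-\alpha},\qquad \int\pi_t(w)\,dw\le\Theta_N:=8Mq^{N+m}. \tag{6}$$

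Here $\Lambda_0=CMb^{(m+1)(d+\alpha)}$ **does not depend on $N$.**

For $k\in\mathbb Z$, write $W^k=\sum_{j>k}V^j$ and $F^k=S+W^k$, where the sum is restricted to $1\le j\le N$.

**Lemma 4.** Let $1\le i\le N$, $s\in\tau_i\mathbb Z$, $t'\in(s,s+\tau_i]$ and $J=(s-(n-1)\tau_i,t']$. Suppose that the level-$i$ windows meeting $J$ are contained in $J$ and succeed. Suppose also that no $V^j$ with $j\le i-\ell$ jumps in $J$. Then

$$\mathsf d_i(t',Z_{t'})\le C\big(r_i+\operatorname{osc}_JF^i\big).$$

*Proof.* Write

$$Z_{t'}=e^{(t'-s)A}Z_s+\int_{(s,t']}e^{(t'-u)A}B\,dV_u.$$

By integration by parts, $F^i$ contributes at most $C\operatorname{osc}_JF^i$ in the norm $|\cdot|_i$.

The remaining jumps have levels $i-\ell<j\le i$. Their windows start at $s$, because $j+m>i$, so there are at most $\ell M$ such jumps. For each of them, replace $u$ by $s$ and drop its term $\xi$. By (4), each error is at most

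$$C\big(\rho_j\tau_{j+m}/\tau_i+r_{j+m}\big)\le C\big(b^{(1+\alpha)\ell-\alpha m}+b^{-1}\big)r_i\le Cr_i/b.$$

The total error is thus at most $r_i$.

After this replacement, the jumps of levels $j<i$ belong to $\rho_{j+1}\mathbb Z^d\subset\rho_i\mathbb Z^d$. Those of level $i$ sum to $-\phi_i(Z_s)$ modulo $\rho_i\mathbb Z^d$, up to an error $C\rho_{i+1}\le Cr_i$. Hence

$$\mathsf d_i\big(t',\,Z_{t'}-e^{(t'-s)A}\Pi_iZ_s\big)\le C\big(r_i+\operatorname{osc}_JF^i\big).$$

The same bound holds on each of the preceding $n-1$ periods. Combine these bounds using the invariance of $\Gamma_i$ and (5). ∎

## 3. The finer corrections are small

We use the following inequality of Burkholder [3, Theorem 21.1]. If $\Delta_l$ are martingale differences for a filtration $(\mathcal G_l)$ and $p\ge2$, then

$$\Big\|\max_j\Big|\sum_{l\le j}\Delta_l\Big|\Big\|_p\le C_p\Big\|\sum_l\mathbb E\big[|\Delta_l|^2\mid\mathcal G_{l-1}\big]\Big\|_{p/2}^{1/2}+C_p\big\|\max_l|\Delta_l|\big\|_p. \tag{7}$$

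We also use the standard stable tail bound $\mathbb P(\operatorname{osc}_JS>x)\le C\lambda|J|x^{-\alpha}$.

**Lemma 5.** For $1\le k\le N$ and every period $J=(s,s+\tau_k]$ of level $k$,

$$\mathbb E\big[(\operatorname{osc}_JW^k)^p\mid\mathcal F_s\big]^{1/p}\le b^{-\delta}r_k .$$

*Proof.* We use downward induction, starting from $W^N=0$. Assume the claim for $i=k+1$. All norms below are conditional on $\mathcal F_s$. Split $J$ into the level-$i$ periods $J_l=(s_l,s_{l+1}]$, $0\le l<q$. The induction hypothesis, (7) and Doob's inequality give

$$\|\operatorname{osc}_JW^i\|_p\le C\sqrt q\,r_i=Cb^{\alpha/2-1}r_k. \tag{8}$$

Call $J_l$ *bad* if its window fails, if $\operatorname{osc}_{J_l}S>r_i$, or if it contains a jump of level at most $k$. Let $\mathcal N$ be the number of bad periods. The first two causes occur somewhere in $J$ with probability at most $Cq2^{-M}\le q^{-p}$. Levels $k-m<j\le k$ make at most $mM$ jumps in $J$. The number of rings of levels $j\le k-m$ in $J$ is Poisson with mean at most $\sum_{j\le k-m}4M\tau_k/\tau_{j+m}\le8M$. Thus $\|\mathcal N\|_p\le CM$.

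Apply Lemma 4 at time $s_l$ whenever $l\ge n$ and none of the preceding $n$ periods is bad. Otherwise use $\mathsf d_i\le C\rho_i$. With the induction hypothesis, this gives

$$\Big\|\sum_l\big(\mathsf d_i(s_l,Z_{s_l})+r_i\big)\Big\|_p\le C(qr_i+M\rho_i). \tag{9}$$

In the window of $J_l$ we have $|h_1|\le C(\mathsf d_i(s_l,Z_{s_l})+r_i)$. Moreover, $h_{j+1}=0$ if $\epsilon_j=1$, and $|h_{j+1}|\le2|h_j|$ otherwise. So the conditional mean of $|h_j|$ is at most $|h_1|$, and that of $|h_j|^2$ is at most $C\rho_i|h_1|$. The increment $\Delta_l$ of $V^i$ over $J_l$ therefore satisfies

$$\mathbb E\big[|\Delta_l|^2\mid\mathcal F_{s_l}\big]\le CM\rho_i\big(\mathsf d_i(s_l,Z_{s_l})+r_i\big).$$

Also $\operatorname{osc}_{J_l}V^i\le CM\rho_i$. By (7) and (9),

$$\|\operatorname{osc}_JV^i\|_p^2\le CM^2(q\rho_ir_i+\rho_i^2)\le CM^2\big(b^{\alpha+\gamma-2}+b^{2\gamma-2}\big)r_k^2.$$

Together with (8), this yields $\|\operatorname{osc}_JW^k\|_p\le CMb^{-3\delta/2}r_k\le b^{-\delta}r_k$. ∎

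## 4. The state at a fixed time

Fix $t\ge0$. In this section and the next, an interval of levels $[x,y]$ means a set of consecutive integers. Define

$$t_k=\tau_k\lfloor t/\tau_k\rfloor-n\tau_k\quad(1\le k\le N),\qquad t_{N+1}=t,\qquad \mathcal A_k=(t_k,t_{k+1}].$$

The $t_k$ increase, and $t-t_k<(n+1)\tau_k$. We record the levels that may be disturbed at time $t$ by two kinds of intervals.

**Runs.** Consider the first $N$ base-$q$ digits of the fractional part of $t$. A *run* is an interval $[x,y]$ with $y-x\ge\ell$ such that digits $x+1,\dots,y-1$ form a maximal string of zeros. Let $\kappa(t)$ be the total number of zeros among the $N$ digits. The function $\kappa$ is $1$-periodic, and

$$\int_0^1q^{\kappa(t)}dt=(2-1/q)^N\le2^N. \tag{10}$$

**Blocks.** For $1\le k\le N$ put $\sigma_k=\max\{\sigma_k',\sigma_k''\}$, where:

- $\sigma_k'=k-j+1$ for the smallest $j\le k-m-1$ such that $V^j$ jumps in $\mathcal A_k$. If there is no such $j$, then $\sigma_k'=0$.
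- $\sigma_k''=0$ if $\operatorname{osc}_{\mathcal A_k}F^k\le r_k$ and all windows of levels in $[k-m,k]$ contained in $\mathcal A_k$ succeed. Otherwise $\sigma_k''$ is the least integer $s\ge L$ with $\operatorname{osc}_{\mathcal A_k}F^k\le(b/2)^sr_k$.

If $\sigma_k>0$, we call $I_k=[k-\sigma_k+1,k]$ a *block*. It may contain nonpositive integers. It is *long* if $\sigma_k\ge L$, and *short* otherwise. A short block has $\sigma_k=\sigma_k'\ge m+2$.

Let $\mathcal I$ be the family of all runs and blocks, counted with multiplicity. It is determined by $t$ and $\sigma=(\sigma_1,\dots,\sigma_N)$. We need three observations.

**(O1)** Suppose that a level-$j$ window starting at $s$ meets $(t_k,t]$, where $j+\ell\le k\le\min\{j+m,N\}$. Then $[j,k]$ lies in a run $[x,y]$ with $t_{y-1}<s$.

Indeed, $0<t-s<(n+2)\tau_k\le\tau_{k-1}$ and $s\in\tau_j\mathbb Z$. So digits $j+1,\dots,k-1$ vanish, and $s=\tau_{y-1}\lfloor t/\tau_{y-1}\rfloor$.

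**(O2)** If $V^j$ jumps in $\mathcal A_k$ and $k\ge j+\ell$, then $[j,k]$ lies in a member of $\mathcal I$ with right endpoint at most $k+1$.

For $k>j+m$ take $I_k$. Otherwise use (O1), noting that $t_{y-1}<s<t_{k+1}$.

**(O3)** The first $m+1$ elements of a short block $[j,k]$ lie in a run with right endpoint at most $k+1$.

This follows in the same way from (O1), applied with $j+m$ in place of $k$.

Call runs and long blocks *principal*. The *core* $\hat I$ of a principal interval is $I$ itself. The core of a short block is obtained by deleting its first $m+1$ elements. By (O3), the cores and the intervals have the same union. Put

$$\Sigma=\sum_{I\in\mathcal I}|\hat I|,\qquad H=\sum_{I\text{ principal}}|I|,\qquad |\sigma|=\sum_k\sigma_k.$$

Then $H\le\Sigma$ and $|\sigma|\le(m+2)\Sigma$. From now on, $\mathbf s$ ranges over the values of $\sigma$ that have positive probability.

**Proposition 6 (probability of a pattern).** With $\Sigma$ and $H$ computed from $t$ and $\mathbf s$,

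$$\mathbb P(\sigma=\mathbf s)\le(CM)^{|\mathbf s|}\,q^{\kappa(t)-\Sigma+\eta H}.$$

*Proof.* Lemma 5, the choice of $p$ and the stable tail bound give, for $x\ge1$,

$$\mathbb P\big(\operatorname{osc}_{\mathcal A_k}F^k>xr_k\mid\mathcal F_{t_k}\big)\le C\big(b^{-\delta p}+\lambda\big)x^{-\alpha}\le\tfrac12q^{-L}x^{-\alpha}.$$

The conditional probability that one of the windows in the definition of $\sigma_k''$ fails is at most $C2^{-M}\le\frac12q^{-L}$. Hence $\mathbb P(\sigma_k''=s\mid\mathcal F_{t_k})\le4^sq^{-s}$ for $s>0$.

The event $\sigma_k'=s>0$ requires a ring of level $j=k-s+1$ in $\mathcal A_k$. Its conditional probability is at most $CM\tau_k/\tau_{j+m}=CMq^{-(s-m-1)}$. Since $\sigma_k$ is $\mathcal F_{t_{k+1}}$-measurable,

$$\mathbb P(\sigma=\mathbf s)\le\prod_{k:s_k>0}(CM)^{s_k}q^{-(s_k-m-1)}.$$

The number $s_k-m-1$ equals $|\hat I_k|$ for a short block, and is at least $(1-\eta)|I_k|$ for a long block. Finally,

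$$\kappa(t)\ge\sum_{\text{runs }I}(|I|-2)\ge(1-\eta)\sum_{\text{runs }I}|I|.$$

Combining these bounds proves the proposition. ∎

Put $\beta=\alpha/(1+\alpha)$.

**Proposition 7 (location of the state).** There is a constant $C_1$ such that the sets $G_i=\{z:\mathsf d_i(t,z)\le C_1r_i\}$ have the following properties.

(a) If $i\in[1,N']$ lies in no member of $\mathcal I$, then $Z_t\in G_i$.

(b) Let $a,c$ be integers with $a+\ell\le c$ and $1\le c\le N$. Suppose that no member of $\mathcal I$ contains $[a,c]$. Then there is a vector $w$ with $|w|\le C_1r_a$ such that $Z_t-Bw\in G_i$ for every $i\in[1,N']$ that satisfies $i\le a+\beta(c-a)$ and lies in no member of $\mathcal I$ with right endpoint at most $c$.

*Proof.* **Step 1.** For integers $\max\{a,1\}\le c'<c''\le N+1$, we claim that

$$\sigma_k\le k-a\ \text{ for all }c'\le k<c''\quad\Longrightarrow\quad\operatorname{osc}_{(t_{c'},t_{c''}]}F^a\le Cr_a. \tag{11}$$

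On $\mathcal A_k$, write $F^a=F^k+\sum_{a<j\le k}V^j$. The first term oscillates by at most $(b/2)^{k-a}r_k=2^{a-k}r_a$, which is summable in $k$. In the second term, level $j$ is counted only on $(t_j,t]$, where it makes at most $(n+1)M$ jumps. These jumps contribute at most $CM\sum_{j>a}\rho_j\le r_a$ in total. This proves (11).

**Step 2.** Let $i\in[1,N']$ and $i<c\le N+1$. Suppose that $i$ lies in no member of $\mathcal I$ with right endpoint at most $c$. We claim that

$$\mathsf d_i(t_c,Z_{t_c})\le Cr_i. \tag{12}$$

We check the hypotheses of Lemma 4 with $t'=t_c$. Since $t_c>\tau_i\lfloor t/\tau_i\rfloor-\tau_i$, the interval $J$ of that lemma lies in $(t_i,t_c]$. By (O2), no level $j\le i-\ell$ jumps there.

Consider a level-$i$ window meeting $J$. It starts before $t_c$. If it met $(t_{i+m},t]$, then (O1) would put $i$ in a run with right endpoint at most $c$. Hence it lies in $(t_i,t_{i+m}]$. The times $t_i,\dots,t_{i+m}$ are multiples of $\tau_{i+m}$, so the window lies in a single $\mathcal A_k$ with $i\le k<\min\{c,i+m\}$. In particular, it is contained in $J$. If it failed, we would have $\sigma_k\ge L$ and $i\in I_k$. So it succeeds.

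Finally, $\sigma_k\le k-i$ for $i\le k<c$, so (11) gives $\operatorname{osc}_JF^i\le Cr_i$. This proves (12). Taking $c=N+1$ proves (a).

**Step 3.** Under the hypothesis of (b), we have $\sigma_k\le k-a$ for all $k\ge c$. By (O2), no level $j\le a$ jumps in $(t_c,t]$. Thus (11) gives $\operatorname{osc}_{(t_c,t]}V\le Cr_a$. Set $w=V_t-V_{t_c}$. Then

$$Z_t-Bw-e^{(t-t_c)A}Z_{t_c}=\int_{t_c}^tAe^{(t-u)A}B\,(V_u-V_{t_c})\,du.$$

The first component of the right side vanishes, and its $j$-th component is at most $Cr_a\tau_c^{j-1}$. For $i\le a+\beta(c-a)$, its norm $|\cdot|_i$ is therefore at most $Cr_a\tau_c/\tau_i\le Cr_i$. Now apply (12). ∎

## 5. Nearby copies are almost singular

Assume the hypotheses of Theorem 1, and take $\vartheta=0$. The restriction on $\alpha$ allows us to choose $\gamma<\min\{1,2-\alpha\}$ with

$$g:=nd\gamma>\max\{d,\alpha\}. \tag{13}$$

Write $\|\mu\wedge\mu'\|$ for the mass of the minimum of two measures. Define

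$$\operatorname{ov}(t,\zeta)=\big\|\operatorname{Law}(Z_t)\wedge\operatorname{Law}(Z_t+e^{tA}\zeta)\big\|.$$

**Proposition 8.** One can choose $\eta$, and then $q$, such that for all $N\ge2m$ and $\zeta$ uniform in $[-1,1]^{nd}$,

$$\mathbb E_\zeta\int_0^2\operatorname{ov}(t,\zeta)\,dt\le Cq^{m-N}40^{-N}.$$

*Proof.* Put $\eta_0=\beta(g-d)/(4g)$ and require $\eta\le\eta_0$. Fix $t\in[0,2]$ and a pattern $\mathbf s$. Let $\nu(i)$ be the number of cores containing $i$, and let $\chi=\mathbf 1_{[1,N']}$. Set

$$E=\sum_{i\in\mathbb Z}|\nu(i)-\chi(i)|,\qquad U=\#\{i\in[1,N']:\nu(i)=0\}.$$

Then $U\le E$ and $\Sigma=N'+E-2U$. We construct two deterministic sets, each of which contains $Z_t$ on $\{\sigma=\mathbf s\}$.

**Step 1: counting boxes.** Let $D_k=\{z:|z|_k\le r_k\}$, so that $D_0=[-1,1]^{nd}$. Say that a set has *density $\omega$ from $j$ to $k$* if its intersection with any translate of $D_j$ can be covered by at most $\omega|D_j|/|D_k|$ translates of $D_k$. Densities over consecutive ranges multiply when the sets are intersected. The whole space has density $C$ over any range $j\le k$.

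The lattice $e^{tA}\Gamma_i$ is $\rho_i/C$-separated for $|\cdot|_i$, and $D_{i-1}\supset\{|z|_i\le\rho_i\}$. Comparing volumes shows that $G_i$ has density $C(r_i/\rho_i)^{nd}\le Cb^{-g}$ from $i-1$ to $i$. The same holds for $G_i+D_i$.

By Proposition 7(a), $Z_t$ lies in the intersection of the $G_i$ over the $U$ uncovered levels. This set has density

$$C^Nb^{-gU} \tag{14}$$

from $0$ to $N$.

**Step 2: information inside principal intervals.** Call a principal interval $I$ *clean* if at most $\eta_0|I|$ of its elements satisfy $\nu>\chi$. Since $\sum_{i:\nu(i)>\chi(i)}\nu(i)\le2E$, the clean intervals have total length at least $H-2E/\eta_0$.

Let $I=[x,y]$ be clean, and put $a=x-2$ and $c=y-2$. Then $c-a\ge\ell$, $c\le N$, and $\eta_0|I|\ge3$. Define

$$\mathcal K_I=\{i\in I:\ i\le a+\beta(c-a),\ \nu(i)=\chi(i)=1\}.$$

We have

$$|\mathcal K_I|\ge\beta|I|-3-\eta_0|I|\ge(\beta-2\eta_0)|I|>0.$$

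In particular, $c\ge1$. We check that Proposition 7(b) applies to all $i\in\mathcal K_I$.

Suppose that some $I'\in\mathcal I$ contains $[a,c]$. Then $I'$ starts to the left of $I$. If $I'$ is short, so does the run given by (O3). Thus $[x,y-2]$ is covered by cores of intervals other than $I$. This contradicts cleanness.

Next, suppose that $i\in\mathcal K_I$ lies in some $I'$ with right endpoint at most $y-2$. Then $I'\ne I$. If $I'$ is short, the run given by (O3) ends at or before $y-1$, so it also differs from $I$. Thus $\nu(i)\ge2$, which is a contradiction.

Proposition 7(b) now gives

$$Z_t\in\bigcup_{|w|\le C_1r_a}\Big(Bw+\bigcap_{i\in\mathcal K_I}G_i\Big). \tag{15}$$

Let $i_-$ and $i_+$ be the least and greatest elements of $\mathcal K_I$. Restrict $w$ to an $r_{i_+}$-net and replace each $G_i$ by $G_i+D_i$. The resulting set contains (15). The net needs at most $Cb^{d(i_+-a)}\le Cb^{d\beta|I|}$ points. Hence (15) has density

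$$C^{|\mathcal K_I|}b^{d\beta|I|-g|\mathcal K_I|}\le C^{|\mathcal K_I|}b^{-c_2|I|},\qquad c_2=\beta(g-d)/2,$$

from $i_--1$ to $i_+$.

The ranges $[i_-,i_+]$ of different clean intervals are disjoint. Indeed, each range lies in its own interval, and its endpoints lie in no other principal interval. So the intersection of the sets (15) has density

$$C^Nb^{-c_2(H-2E/\eta_0)} \tag{16}$$

from $0$ to $N$.

**Step 3: probability times density.** Let $G_{\mathbf s}$ be the set with the smaller of the bounds (14) and (16), and call that bound $\omega_{\mathbf s}$. Write $p_{\mathbf s}=\mathbb P(\sigma=\mathbf s)$. By Proposition 6,

$$p_{\mathbf s}\omega_{\mathbf s}\le C^N(CM)^{|\mathbf s|}q^{\kappa(t)-N'}b^{-X+\alpha\eta H},$$

where

$$X=\alpha(E-2U)+\max\{gU,\ c_2(H-2E/\eta_0)\}.$$

Using $0\le U\le E$ and (13), we obtain

$$X\ge\min\{\alpha,g-\alpha\}\,E,\qquad X\ge c_2H-(\alpha+2c_2/\eta_0)E.$$

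Thus $X\ge c_3(E+H)$, where $c_3>0$ depends only on $\alpha,n,d,\gamma$. We now fix $\eta=\min\{\eta_0,c_3/(2\alpha)\}$, so that

$$X-\alpha\eta H\ge c_3(E+H)/2.$$

Every short block starts in a run and has length less than $L$. Hence the members of $\mathcal I$ cover at most $(L+1)H$ integers, and $N'\le E+(L+1)H$. Also $N\le2N'$ and $|\mathbf s|\le(m+2)(N'+E)$. It follows that $N+|\mathbf s|\le C(E+H)$. For $q$ large enough, independently of $N$, we conclude that

$$p_{\mathbf s}\omega_{\mathbf s}\le q^{\kappa(t)-N'}100^{-N-|\mathbf s|},\qquad\text{and hence}\qquad\Big(\sum_{\mathbf s}\sqrt{p_{\mathbf s}\omega_{\mathbf s}}\Big)^2\le q^{\kappa(t)-N'}81^{-N}. \tag{17}$$

**Step 4: the random shift.** Let $\mu_{\mathbf s}=\mathbb P(Z_t\in\cdot\,,\ \sigma=\mathbf s)$, and let $\mu_{\mathbf s}^\zeta$ be its translate by $e^{tA}\zeta$. The measure $\mu_{\mathbf s}$ has mass $p_{\mathbf s}$ and is carried by $G_{\mathbf s}$.

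The map $e^{tA}$ preserves volume, and $e^{tA}D_0$ is covered by $C$ translates of $D_0$. So $\mathbb P_\zeta(z\pm e^{tA}\zeta\in G_{\mathbf s})\le C\omega_{\mathbf s}$ for every $z$. Therefore

$$\mathbb E_\zeta\|\mu_{\mathbf s}\wedge\mu_{\mathbf s'}^\zeta\|\le C\min\{p_{\mathbf s}\omega_{\mathbf s'},\ p_{\mathbf s'}\omega_{\mathbf s}\}\le C\sqrt{p_{\mathbf s}\omega_{\mathbf s}\,p_{\mathbf s'}\omega_{\mathbf s'}}.$$

The overlap $\operatorname{ov}(t,\zeta)$ is at most $\sum_{\mathbf s,\mathbf s'}\|\mu_{\mathbf s}\wedge\mu_{\mathbf s'}^\zeta\|$. Apply (17) and integrate in $t$ using (10). ∎

## 6. Proofs of Theorem 1 and Corollary 2

**Lemma 9 (gluing).** Let $\mu_1,\mu_2$ be finite Borel measures on a Euclidean space with variable $y$. Let $k_1(y,w)$ and $k_2(y,w)$ be Borel functions satisfying the three conditions in (6), and let $\varepsilon>0$.

There is a smooth $k(y,w)$, even in $w$ and compactly supported in $\{w\ne0\}$, with $0\le k\le\Lambda_0|w|^{-d-\alpha}$ and

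$$\sum_{i=1}^2\iint|k-k_i|\,dw\,d\mu_i\le2\Theta_N\|\mu_1\wedge\mu_2\|+\varepsilon. \tag{18}$$

There is also $\varphi\in C_c^\infty$ with $0\le\varphi\le1$ and

$$\int(1-\varphi)\,d\mu_1+\int\varphi\,d\mu_2\le\|\mu_1\wedge\mu_2\|+\varepsilon. \tag{19}$$

*Proof.* The Hahn decomposition gives a set $\mathcal H$ with $\mu_1(\mathcal H^c)+\mu_2(\mathcal H)=\|\mu_1\wedge\mu_2\|$. The functions $\tilde k=k_1\mathbf 1_{\mathcal H}+k_2\mathbf 1_{\mathcal H^c}$ and $\mathbf 1_{\mathcal H}$ satisfy (18) and (19) with $\varepsilon=0$.

Approximate $|w|^{d+\alpha}\tilde k$ by smooth compactly supported functions with values in $[0,\Lambda_0]$, in $L^1$ of the Radon measure $(\mu_1+\mu_2)\otimes|w|^{-d-\alpha}dw$ on $\{w\ne0\}$. Then symmetrize in $w$. Approximate $\mathbf 1_{\mathcal H}$ in $L^1(\mu_1+\mu_2)$ in the same way. ∎

### Proof of Theorem 1

Fix $q$ as in Proposition 8, and put $\Lambda=\lambda+\Lambda_0$. By that proposition, $\Theta_N\mathbb E_\zeta\int_0^2\operatorname{ov}\,dt\to0$ as $N\to\infty$. Given $\varepsilon>0$, we can therefore choose $N$ and a point $|\zeta|\le\varepsilon$ such that

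$$\Theta_N\int_0^2\operatorname{ov}(t,\zeta)\,dt\le\varepsilon.$$

Choose $T\in[1,2]$ with $\operatorname{ov}(T,\zeta)\le\varepsilon$.

Put $Z^{(1)}_t=Z_t$ and $Z^{(2)}_t=Z_t+e^{tA}\zeta$. Both solve $dZ=AZ\,dt+B\,dV$. Let $\mu_i$ be the image of $dt\otimes\mathbb P$, for $0\le t\le T$, under $(t,Z^{(i)}_t)$. Let $k_i(t,z,w)$ be the conditional mean of $\pi_t(w)$ given $(t,Z^{(i)}_t)=(t,z)$. These functions inherit (6).

Since $\|\mu_1\wedge\mu_2\|=\int_0^T\operatorname{ov}\,dt$, Lemma 9 gives $k$ for which the left side of (18) is at most $3\varepsilon$. Applied to the laws of $Z^{(1)}_T$ and $Z^{(2)}_T$, it gives $\varphi$ for which the left side of (19) is at most $2\varepsilon$.

Set $K=\lambda+|w|^{d+\alpha}k$. This is smooth and satisfies (2). Solve

$$\partial_tu+Az\cdot\nabla u+\mathcal L_Ku=0\quad(0\le t\le T),\qquad u(T,\cdot)=\varphi.$$

To justify solvability, write $\mathcal L_K=\mathcal L_\lambda+\mathcal J_t$, where $\mathcal J_tf(z)=\int(f(z+Bw)-f(z))k(t,z,w)\,dw$. In the variable $e^{-tA}z$, the evolution without $\mathcal J_t$ is convolution with probability measures. The operator $\mathcal J_t$ is bounded on every $C_b^j$ and continuous in $t$. The Duhamel series therefore gives a classical solution. We have $0\le u\le1$, because $\mathcal J_t1=0$ and $\mathcal J_t+R$ preserves positivity for a large constant $R$.

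Itô's formula gives

$$\mathbb E\varphi(Z^{(i)}_T)-u(0,Z^{(i)}_0)=\iint\big(u(t,z+Bw)-u(t,z)\big)(k_i-k)\,dw\,d\mu_i.$$

It follows that $u(0,0)-u(0,\zeta)\ge1-5\varepsilon$. Reverse time and replace $\varepsilon$ by $\varepsilon/5$. ∎

### Proof of Corollary 2

By the definition of $n$, there is a vector $\xi$ such that $\xi^{\mathsf T}A^jB=0$ for $j\le n-2$ and $e^{\mathsf T}:=\xi^{\mathsf T}A^{n-1}B$ is a unit vector. Put $y_j(z)=\xi^{\mathsf T}A^{n-j}z$. Then $Az\cdot\nabla y_j=y_{j-1}$ for $j\ge2$. A jump $Bw$ changes only $y_1$, by $e\cdot w$.

Take $u,K,\zeta$ from Theorem 1 for the chain of length $n$ with one-dimensional components. Define

$$u_r(t,z)=u\Big(r^{-\alpha}t,\ \big(r^{-1-\alpha(j-1)}y_j(z)\big)_{j=1}^n\Big).$$

The image of $|w|^{-d-\alpha}dw$ under $w\mapsto e\cdot w$ is $c_*|h|^{-1-\alpha}dh$, with $c_*=c_*(d,\alpha)>0$. Use the coefficient $c_*^{-1}K$, evaluated at the same rescaled point and at $h=e\cdot w/r$.

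Then $u_r$ solves (1) up to an error of size $r^{-1}|\xi^{\mathsf T}A^nz|\,|\partial_1u|$. This is at most $C\|\partial_1u\|_\infty$ on $Q_r$. The source term in the proposed estimate therefore tends to zero as $r\to0$.

Finally, seek $z=\sum_jc_jA^{j-1}Be$ with $y_j(z)=r^{1+\alpha(j-1)}\zeta_j$ for all $j$. This system is upper triangular with unit diagonal. Its solution satisfies $|c_j|\le C\varepsilon r^{1+\alpha(j-1)}$, and the same bound holds for $|E_jz|$. Given $\varrho$, a sufficiently small $\varepsilon$ thus ensures that $(0,z)\in Q_{\varrho r}$ for every $r\le1$. Letting $r\to0$, the estimate would give $1/2\le C\varrho^\theta$ for every $\varrho\in(0,1]$, which is impossible. ∎

## 7. Proof of Theorem 3

It suffices to work in $\mathbb R^2$, since $u$ can be taken independent of any further variables. We use Sections 2–4 with $n=d=1$. Then $Z=V$, and the sets $G_i=\{x:\operatorname{dist}(x,\rho_i\mathbb Z)\le C_1r_i\}$ do not depend on time. Choose

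$$0<\gamma<\min\{1,\alpha,2-\alpha\},\qquad\theta=\gamma/\alpha,\qquad\eta=\theta/8.$$

The choice of $q$ below will not depend on $\varepsilon$. Given $\varepsilon$, fix $i_0\ge0$ with $2\rho_{i_0+1}\le\varepsilon$. For large $N$ put $J=N'-i_0$, and define

$$\Psi(x)=\#\{i:\ i_0<i\le N',\ x\notin G_i\}.$$

**Step 1: an exponential moment.** By Proposition 7(a),

$$\Psi(V_t)\le\min\{\Sigma,N\}\le(1-2\eta)\Sigma+2\eta N.$$

Use Proposition 6, together with $H\le\Sigma$ and $|\mathbf s|\le(m+2)\Sigma$. For large $q$ we obtain

$$\mathbb E\,q^{\Psi(V_t)}\le q^{\kappa(t)+2\eta N}\sum_{\mathbf s}\big(CMq^{-\eta/(m+2)}\big)^{|\mathbf s|}\le2^Nq^{\kappa(t)+2\eta N}.$$

Now choose the starting time $\vartheta$ uniformly in $[0,1)$, and regard it as known initially. Let the two coordinates of $X_t$, $t\ge0$, be independent copies of $V_{\vartheta+t}$, with independent starting times. Write $\Psi(x)=\Psi(x_1)+\Psi(x_2)$ for $x\in\mathbb R^2$. By (10),

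$$\mathbb E\,q^{\Psi(X_t)}\le16^Nq^{\theta N/2}\qquad\text{for all }t\ge0. \tag{20}$$

**Step 2: a shift that separates every level.** Choose the two coordinates of $\zeta$ independently. Each has the form $\sum_{i_0<i\le N'}\zeta^{(i)}$, where the $\zeta^{(i)}$ are independent and uniform on $\rho_{i+1}\mathbb Z\cap[\rho_i/4,\rho_i/2]$. Then $|\zeta|\le\varepsilon$.

For each $i_0<i\le N'$, both coordinates of $\zeta$ are at distance at least $\rho_i/4>2C_1r_i$ from $\rho_i\mathbb Z$. Consequently

$$\Psi(x)+\Psi(x\pm\zeta)\ge2J\qquad(x\in\mathbb R^2). \tag{21}$$

Whether a coordinate of $x\pm\zeta$ lies in $G_i$ depends only on the terms $\zeta^{(j)}$ with $j\ge i$. Given those with $j>i$, this event has probability at most $Cr_i/\rho_i\le Cq^{-\theta}$. Successive conditioning gives

$$\mathbb E_\zeta\,q^{\theta(2J-\Psi(x\pm\zeta))}\le C^N. \tag{22}$$

If $\Psi(x\pm\zeta)\le\Psi(x)$, then $\Psi(x)\ge J$ by (21). In that case

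$$1\le q^{(1-\theta)(\Psi(x)-J)+\theta(\Psi(x)-\Psi(x\pm\zeta))}=q^{-(1+\theta)J}\,q^{\Psi(x)}\,q^{\theta(2J-\Psi(x\pm\zeta))}. \tag{23}$$

Let $\mu_1=\int_0^\infty e^{-t}\operatorname{Law}(X_t)\,dt$, and let $\mu_2$ be its translate by $\zeta$. Put $\mathcal H=\{x:\Psi(x)<\Psi(x-\zeta)\}$. By (20), (22) and (23),

$$\mathbb E_\zeta\|\mu_1\wedge\mu_2\|\le\mathbb E_\zeta\big[\mu_1(\mathcal H^c)+\mu_2(\mathcal H)\big]\le2q^{2(m+i_0)}q^{-N}\big(Cq^{-\theta/2}\big)^N.$$

Take $q$ so large that $Cq^{-\theta/2}\le1/2$. For large $N$, some value of $\zeta$ then satisfies $\Theta_N\|\mu_1\wedge\mu_2\|\le\varepsilon$. Fix such a value.

**Step 3: an elliptic equation.** Under $e^{-t}dt\otimes\mathbb P$, condition the added jump intensity of each coordinate on $X_t$, and separately on $X_t+\zeta$. Lemma 9 gives smooth kernels $k^{(1)},k^{(2)}$ for the two coordinate directions, each with error at most $3\varepsilon$ in (18). It also gives $\varphi$ with error at most $2\varepsilon$ in (19).

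Let $\mathcal L_0$ be the generator of two independent copies of $S$. Set

$$\mathcal Jf(x)=\sum_{j=1}^2\int\big(f(x+he_j)-f(x)\big)k^{(j)}(x,h)\,dh,\qquad\mathcal L=\mathcal L_0+\mathcal J.$$

For a large constant $R$, the map $v\mapsto(1+R-\mathcal L_0)^{-1}(\varphi+(\mathcal J+R)v)$ is a contraction of $C_b$ that preserves $0\le v\le1$. Its fixed point satisfies $v=(1-\mathcal L_0)^{-1}(\varphi+\mathcal Jv)$.

The function $\varphi+\mathcal Jv$ is bounded with compact support. The resolvent maps $H^s$ to $H^{s+\alpha}$, and $\mathcal J$ preserves $H^s$. Hence $v\in C_b^\infty$, $v-\mathcal Lv=\varphi$, and $|\mathcal Lv|\le1$.

Apply Itô's formula to $e^{-t}v(X_t)$ and $e^{-t}v(X_t+\zeta)$. As in Section 6,

$$\Big|v(0)-\int\varphi\,d\mu_1\Big|+\Big|v(\zeta)-\int\varphi\,d\mu_2\Big|\le6\varepsilon.$$

Thus $v(0)-v(\zeta)\ge1-8\varepsilon$.

**Step 4: removing the right-hand side.** Using smooth cutoffs in $x_1$, choose $u\in C_b^\infty$ with $-1\le u\le2$ such that

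$$u=v\ \text{ if }|x_1|\le2,\qquad u=2\ \text{ if }3\le|x_1|\le6,\qquad u=-1\ \text{ if }|x_1|\ge7.$$

On the strip $|x_1|\le1$ we have $|\mathcal Lu|\le C_*$, where $C_*$ depends only on $\alpha$ and $\lambda+\Lambda_0$.

Fix smooth even probability densities $\psi_+$ and $\psi_-$, supported in $4\le|h|\le5$ and $8\le|h|\le9$ respectively. On the strip, add to the kernel in direction $e_1$ the nonnegative function

$$\frac{C_*-\mathcal Lu(x)}{2-v(x)}\,\psi_+(h)+\frac{C_*}{1+v(x)}\,\psi_-(h).$$

The new operator applied to $u$ equals $\mathcal Lu+(C_*-\mathcal Lu)-C_*=0$. Its coefficients are smooth and even in $h$. They are bounded below by $\lambda$, and above by a constant independent of $\varepsilon$. Replacing $\varepsilon$ by $\varepsilon/8$ completes the proof. ∎

## References

1. R. F. Bass and Z.-Q. Chen, *Regularity of harmonic functions for a class of singular stable-like processes*, Math. Z. 266 (2010).
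2. R. F. Bass and D. A. Levin, *Harnack inequalities for jump processes*, Potential Anal. 17 (2002).
3. D. L. Burkholder, *Distribution function inequalities for martingales*, Ann. Probab. 1 (1973).
4. L. Caffarelli and L. Silvestre, *Regularity theory for fully nonlinear integro-differential equations*, Comm. Pure Appl. Math. 62 (2009).
5. X. Fernández-Real and X. Ros-Oton, *Integro-Differential Elliptic Equations*, Birkhäuser, 2024; arXiv:2411.12455.
6. X. Fernández-Real and X. Ros-Oton, *Schauder and Cordes–Nirenberg estimates for nonlocal elliptic equations with singular kernels*, arXiv:2308.11383.
7. I. Gyöngy, *Mimicking the one-dimensional marginal distributions of processes having an Itô differential*, Probab. Theory Related Fields 71 (1986).
8. Z. Hao, M. Wu and X. Zhang, *Schauder estimates for nonlocal kinetic equations and applications*, J. Math. Pures Appl. 140 (2020).
9. Z. Hao and X. Zhang, *Harnack estimates for nondivergence kinetic equations*, arXiv:2609.15534.
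10. C. Imbert and L. Silvestre, *The Schauder estimate for kinetic integral equations*, Anal. PDE 14 (2021).
11. C. Imbert and L. Silvestre, *The weak Harnack inequality for the Boltzmann equation without cut-off*, J. Eur. Math. Soc. 22 (2020).
12. Y. Jiang and L. Xu, *A counterexample to integral Aleksandrov–Bakelman–Pucci estimates for a nonlocal operator*, arXiv:2610.16162.
13. A. Loher, C. Mooney, C. Mouhot, L. Niebel, L. Silvestre and Y. Zhu, *An Aleksandrov estimate for kinetic equations with rough coefficients*, arXiv:2610.13921.
14. L. Marino, *Schauder estimates for degenerate Lévy Ornstein–Uhlenbeck operators*, J. Math. Anal. Appl. 500 (2021).
15. R. W. Schwab and L. Silvestre, *Regularity for parabolic integro-differential equations with very irregular kernels*, Anal. PDE 9 (2016).
16. L. Silvestre, *Regularity estimates and open problems in kinetic equations*, arXiv:2204.06401.
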